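\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def \R {{\mathbb R}}
\def \N {{\mathbb N}}
\def \E {{\mathbb E}}
\def \P {{\mathbb P}}
\def \Sph {{\mathbb S}}
\def \one {{\mathbf 1}}
\def \ra {\rightarrow}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Minimal Dirichlet eigenvalues and P\'olya's conjecture\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain lower bounds for the Dirichlet eigenvalues $\lambda_k$, $k\in\N$, of arbitrary open sets of finite measure in $\R^m$. We prove that for all large $m$ P\'olya's conjectured inequality holds up to a factor $1-e^{-cm^{1/5}}$, uniformly in the set and in $k$, and that it holds without loss for all $k\le e^{cm^{6/5}}$. Here $c>0$ is an absolute constant.

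\vskip 0.5truecm
\noindent
{\it AMS} 2020 {\it subject classifications.} 35P15, 35P20, 47A55, 49Q10.
\end{abstract}

\section{Introduction.}\label{Introduction}

How small can the $k$'th eigenvalue of a membrane of given size be? The answer is known for $k=1$ and $k=2$. For large $k$ even its leading order is an open problem, which goes back to P\'olya.

Let $\Omega\subset\R^m$, $m\ge2$, be a non-empty open set of finite Lebesgue measure $|\Omega|$, and let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be the eigenvalues of its Dirichlet Laplacian, repeated according to multiplicity. We write $\omega_m$ for the measure of the unit ball, and put
\begin{equation*}
N(\lambda)=\#\{k\in\N:\lambda_k(\Omega)\le\lambda\},\qquad W(\lambda)=(2\pi)^{-m}\omega_m|\Omega|\lambda^{m/2}.
\end{equation*}
By Weyl's law $N(\lambda)/W(\lambda)\ra1$ as $\lambda\ra\infty$. P\'olya's conjecture is the inequality $N(\lambda)\le W(\lambda)$ for all $\lambda>0$, that is,
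\begin{equation}\label{polya}
\lambda_k(\Omega)\ge4\pi^2(\omega_m|\Omega|)^{-2/m}k^{2/m},\quad k\in\N.
\end{equation}

The conjecture is closely tied to the variational problem
\begin{equation*}
\lambda_k^*(m):=\inf\{\lambda_k(\Omega):\Omega\textup{ open in }\R^m,\ |\Omega|=1\},
\end{equation*}
which has a quasi-open minimiser by \cite{B,MP}. Colbois and El Soufi \cite{CE} showed that the limit
\begin{equation*}
L_m:=\lim_{k\ra\infty}\frac{\omega_m\lambda_k^*(m)^{m/2}}{(2\pi)^mk}
\end{equation*}
exists and is the infimum of this sequence. So $L_m\le1$, with equality precisely when \eqref{polya} holds for all open sets in $\R^m$. Within the class of cuboids the problem is well understood: the minimisers converge to a cube as $k\ra\infty$. This is due to Antunes and Freitas \cite{AF} for $m=2$, to van den Berg and Gittins \cite{vdBG} for $m=3$, and to Gittins and Larson \cite{GL} for $m\ge4$.

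P\'olya \cite{P} proved \eqref{polya} for sets which tile $\R^m$, and Filonov, Levitin, Polterovich and Sher \cite{FLPS} proved it for balls. Recently Tang and Wang \cite{TW} obtained it for bounded simply connected planar sets, see also \cite{Ba}. For general open sets the basic result is that of Berezin \cite{Be} and of Li and Yau \cite{LY}, see also \cite{La}:
\begin{equation}\label{BLY}
N(\lambda)\le\Big(1+\frac2m\Big)^{m/2}W(\lambda).
\end{equation}
The factor in \eqref{BLY} increases to $e$ as $m\ra\infty$. Lower order corrections were found in \cite{M,KVW}, and improvements for convex sets in \cite{FL}. Jiang and Lin \cite{JL} obtained the factor $1+\epsilon$ above a threshold which depends on $\Omega$. For $m=2$, Speciel \cite{Sp} lowered the factor from $2$ to $3/2$. As far as we know, it has remained open whether $L_m\ra1$ as $m\ra\infty$.

In this paper we show that $L_m\ra1$ faster than any power of $1/m$. The boundary of $\Omega$ enters through the following quantity, which requires no regularity. Let $Z$ be a standard Gaussian vector in $\R^m$, and put
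\begin{equation*}
\beta_\Omega(r)=|\Omega|^{-1}\,\E\,|\Omega\setminus(\Omega+rZ)|,\quad r>0.
\end{equation*}
Our result is as follows.

\begin{theorem}\label{T1}
There exist absolute constants $c>0$ and $m_0\in\N$ such that the following hold for every $m\ge m_0$ and every non-empty open set $\Omega\subset\R^m$ of finite measure.
\begin{enumerate}
\item[\textup{(i)}] For all $k\in\N$,
\begin{equation}\label{e1.3}
\frac{\omega_m|\Omega|\,\lambda_k(\Omega)^{m/2}}{(2\pi)^mk}\ge1+c\min\{1,m^{1/2}k^{-1/m}\}-e^{-cm^{1/5}}.
\end{equation}
In particular, \eqref{polya} holds for all $k\le e^{cm^{6/5}}$, and $1-e^{-cm^{1/5}}\le L_m\le1$.
\item[\textup{(ii)}] For all $\lambda>0$,
\begin{equation}\label{e1.4}
N(\lambda)\le\Big(1+e^{-cm^{1/5}}-c\,\beta_\Omega\big((m/\lambda)^{1/2}\big)\Big)W(\lambda).
\end{equation}
\end{enumerate}
\end{theorem}

The term $m^{1/2}k^{-1/m}$ in \eqref{e1.3} has the same order, in both $k$ and $m$, as the relative size of the second term in Weyl's law for the ball. Theorem~\ref{T1} does not settle P\'olya's conjecture in any dimension, because of the term $e^{-cm^{1/5}}$. The constants are effective, but we have not optimised them and our $m_0$ is very large.

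The reason for Theorem~\ref{T1} is the following. The Berezin--Li--Yau argument gives the correct bound for an average of $N$. The loss in \eqref{BLY} comes from the possibility that eigenvalues cluster just below $\lambda$. A commutator identity shows that clustering requires a substantial change of momentum at the boundary. When $m$ is large, however, a collision with the boundary changes a typical component of the momentum only by a fraction of order $m^{-1/2}$, however rough the boundary is. This is a consequence of the concentration of measure on the sphere.

Several of our tools have well-known antecedents. The commutator identity, Lemma~\ref{L4.2}, is an analogue for determinants of the trace identities of Harrell and Stubbe \cite{HS}; a trace identity is also the basis of \cite{Sp}. Lemma~\ref{L3.2} refines Berezin's argument, and keeps track of the remainder in a way similar to \cite{FLLS}. In Lemma~\ref{L4.4} we average over a coupling constant, as in Wegner's estimate \cite{We}.

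In Section~\ref{S2} we deduce part (i) from part (ii). In Section~\ref{S3} we replace the Laplacian by a trace class operator, and prove the key lemmata on its averaged counting function and on the change of momentum. In Section~\ref{S4} we show that the determinant of this operator is nearly proportional to $W(\lambda)$. The proof of Theorem~\ref{T1}(ii) is completed in Section~\ref{S5}. Throughout, $m$ is assumed to be large, and $C,c$ denote positive absolute constants which may change from line to line.

\section{Proof of Theorem~\ref{T1}(i).}\label{S2}

\begin{proof}
We assume \eqref{e1.4}, with constant $c_0$, and note that \eqref{e1.4} remains true if $c_0$ is decreased. Let $\lambda=\lambda_k(\Omega)$, $r=(m/\lambda)^{1/2}$ and $|\Omega|=\omega_mR^m$. The left-hand side of \eqref{e1.3} equals $W(\lambda)/k$, so we may assume that $W(\lambda)\le2k$.

By the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, $\beta_\Omega(r)$ is at least its value for the ball of radius $R$. A point $x$ of this ball with $|x|>R-r$ is moved outside by $rZ$ whenever $Z\cdot x\ge|x|$. Hence
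\begin{equation*}
\beta_\Omega(r)\ge\P(Z_1\ge1)\big(1-(1-r/R)_+^m\big)\ge c\min\{1,mr/R\}.
\end{equation*}
Since $\omega_m\ge(2m^{-1/2})^m$, we have that $W(\lambda)^{1/m}\ge2R/(\pi rm^{1/2})$. Therefore $\beta_\Omega(r)\ge c\min\{1,m^{1/2}k^{-1/m}\}$. By \eqref{e1.4},
\begin{equation*}
k\le N(\lambda)\le(1+t)W(\lambda),\qquad t=e^{-c_0m^{1/5}}-c\min\{1,m^{1/2}k^{-1/m}\}.
\end{equation*}
Thus $W(\lambda)/k\ge(1+t)^{-1}\ge1-t$, which gives \eqref{e1.3}. If $k\le e^{cm^{6/5}}$ and $m$ is large, then the right-hand side of \eqref{e1.3} is at least $1$. The lower bound for $L_m$ is immediate from \eqref{e1.3}.
\end{proof}

\section{Key lemmata to pass to a trace class operator.}\label{S3}

Inequality \eqref{e1.4} is invariant under dilations, so from now on we take $\lambda=m$. We write
\begin{equation*}
\chi=\one_\Omega,\qquad W=W(m),\qquad\varrho=W/|\Omega|,\qquad\beta=\beta_\Omega(1).
\end{equation*}
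Functions of $x$ act on $L^2(\R^m)$ by multiplication, and functions of $p$ act as Fourier multipliers. We put $\hat V(q)=\int e^{-iq\cdot x}V(x)\,dx$, $d^*p=(2\pi)^{-m}dp$ and $\|\phi\|_*^2=\int|\phi|^2\,d^*p$. The trace norm and the Hilbert--Schmidt norm are denoted by $\|\cdot\|_{S_1}$ and $\|\cdot\|_{S_2}$; for these and for determinants we refer to \cite{Si}.

Let $V\in L^1\cap L^\infty$ be a function of $x$, and let $\phi_1,\phi_2\in L^2$ be functions of $p$. Then $\phi_1V\phi_2$ is a product of two Hilbert--Schmidt operators, and
\begin{align}
\|\phi_1V\phi_2\|_{S_1}&\le\|V\|_1\|\phi_1\|_*\|\phi_2\|_*,\label{e3.1}\\
\|\phi_1V\phi_2\|_{S_2}^2&=\int|\hat V(q)|^2\int|\phi_1(p+q)\phi_2(p)|^2\,d^*p\,d^*q\le\|V\|_2^2\|\phi_1^2\|_*\|\phi_2^2\|_*.\label{e3.2}
\end{align}
We use the polar coordinates
\begin{equation}\label{e3.3}
u=\frac m2\log\frac{|p|^2}m,\qquad\omega=\frac p{|p|},\qquad d^*p=\varrho\,e^u\,du\,d\omega,
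\end{equation}
where $d\omega$ is the uniform probability measure on $\Sph^{m-1}$.

Let $\epsilon=10^{-6}$ and $\alpha=\frac14+\frac{2\epsilon}{1+\epsilon}$. For $\sigma\in\R$ we define
\begin{equation*}
f(u)=\frac{1+\epsilon}{e^{u/4}+\epsilon e^{9u/4}},\qquad g_\sigma(p)=f(u(p)-\sigma),\qquad b_\sigma=g_\sigma^{1/2}.
\end{equation*}
Then $\int g_\sigma\,d^*p=C\varrho e^\sigma$, $\int g_0^2\,d^*p=C\varrho$, and
\begin{equation}\label{e3.4}
e^{t/4}g_\sigma\le g_{\sigma+t}\le e^{9t/4}g_\sigma,\quad t\ge0.
\end{equation}
The trace class operators $b_\sigma\chi b_\sigma$ and $\chi g_\sigma\chi$ have the same non-zero eigenvalues. Let $n(\sigma)$ be the number of these eigenvalues in $[1,\infty)$.

\begin{lemma}\label{L3.1}
We have that $1-\alpha u\le f(u)\le e^{-\alpha u}$ for all $u\in\R$, and $N(m)\le n(0)$.
\end{lemma}

\begin{proof}
The function $\ell=-\log f$ satisfies $\ell(0)=0$, $\ell'(0)=\alpha$ and $0\le\ell''(u)\le4\epsilon e^{2u}$. Convexity of $\ell$ gives the upper bound. For $u<1/\alpha$ we have that $4\epsilon e^{2u}\le\alpha^2(1-\alpha u)^{-2}$. Indeed, for $u\ge0$ this follows from $4\epsilon e^8\le1/16$, and for $u\le0$ from $e^u(1-\alpha u)\le1$. Hence $\ell(u)\le-\log(1-\alpha u)$ for $u<1/\alpha$. The lower bound follows, since it is trivial for $u\ge1/\alpha$.

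As $u(p)\le(|p|^2-m)/2$, we obtain that $g_0(p)\ge1-\alpha(|p|^2-m)/2$. So $\langle\varphi,g_0\varphi\rangle\ge\|\varphi\|_2^2$ on the span of the Dirichlet eigenfunctions with eigenvalue at most $m$. By the min-max principle, $N(m)\le n(0)$.
\end{proof}

The next lemma bounds an average of $n$, with a gain which is proportional to $\beta$.

\begin{lemma}\label{L3.2}
We have that
\begin{equation}\label{e3.5}
\alpha\int_{-\infty}^0n(\sigma)e^{-\alpha\sigma}\,d\sigma\le\Big(\frac\alpha{1-\alpha}-c\beta\Big)W.
\end{equation}
\end{lemma}

\begin{proof}
We first express $\beta$ in terms of $\hat\chi$. Let
\begin{equation*}
I=\int\min\{1,|q|^2\}|\hat\chi(q)|^2\,d^*q,\qquad J=\int_{|q|\ge1}|\hat\chi(q)|^2\,d^*q.
\end{equation*}
By Plancherel's theorem, $|\Omega|\beta_\Omega(r)=\int(1-e^{-r^2|q|^2/2})|\hat\chi(q)|^2\,d^*q$. So
\begin{equation}\label{e3.6}
\tfrac38I\le\beta|\Omega|\le I.
\end{equation}
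Since $|\Omega\setminus(\Omega+x)|\le2|\Omega\setminus(\Omega+x/2)|$, we have that $\beta|\Omega|\le2|\Omega|\beta_\Omega(1/2)\le2J+I/4$. Hence $I\le16J$, and $J\ge\beta|\Omega|/16$.

The function $e^{-\alpha u}$ is a multiple of $|p|^{-\alpha m}$. It is locally integrable and vanishes at infinity, so $\chi e^{-\alpha u}\chi$ is compact. Let $t_j$ be its eigenvalues, let $P$ be its spectral projection for $(1,\infty)$, and put $Q=\chi-P$ and $a=e^{-\alpha u}-1$. By Lemma~\ref{L3.1}, $n(\sigma)\le\#\{j:t_j\ge e^{-\alpha\sigma}\}$. So the left-hand side of \eqref{e3.5} is at most
\begin{equation*}
\sum_j(t_j-1)_+=\Tr(\chi a_+\chi)-\Tr(Qa_+Q)-\Tr(Pa_-P).
\end{equation*}
By \eqref{e3.3}, $\Tr(\chi a_+\chi)=\alpha W/(1-\alpha)$. Let $\Pi_-=\one_{\{u\le-1\}}$ and $\Pi_+=\one_{\{u\ge1\}}$. Then $a_+\ge\Pi_-/5$ and $a_-\ge\Pi_+/5$, whence
\begin{equation*}
\Tr(Qa_+Q)+\Tr(Pa_-P)\ge\tfrac15\big(\|\Pi_-Q\|_{S_2}^2+\|P\Pi_+\|_{S_2}^2\big)\ge\tfrac1{10}\|\Pi_-\chi\Pi_+\|_{S_2}^2.
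\end{equation*}
Let $|q|\ge1$. If $-2\le u(p)\le-1$ and $p\cdot q\ge4|q|$, then $|p|^2\ge m-4$ and $|p+q|^2\ge m+4$, so that $u(p+q)\ge1$. These $p$ form a set of $d^*p$-measure at least $c\varrho$, since each coordinate of $m^{1/2}\omega$ converges in law to a standard Gaussian. Computing the Hilbert--Schmidt norm as in \eqref{e3.2}, we obtain that $\|\Pi_-\chi\Pi_+\|_{S_2}^2\ge c\varrho J\ge c\beta W$.
\end{proof}

We now turn to the change of momentum. For $e\in\Sph^{m-1}$ we put
\begin{equation*}
p_e=p\cdot e,\qquad v_e=e\cdot\nabla u=mp_e/|p|^2,
\end{equation*}
and we write $\E_e$ for the average over $e$. We use the standard bound \cite[Lemma 2.2]{Bl}
\begin{equation}\label{e3.7}
\P(|\omega\cdot e|\ge t)\le2e^{-mt^2/2},\quad t>0.
\end{equation}
Fix a real, even Schwartz function $\psi$ on $\R$ such that $0\le\hat\psi\le1$, and $\hat\psi=1$ on $[-1,1]$. Let $1\le\Lambda\le m^{1/2}$ and $h=m^{1/2}/\Lambda$. For real $V\in L^1\cap L^\infty$ and $T=b_\sigma Vb_\sigma$ we define
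\begin{equation}\label{e3.8}
F_e(x)=\frac1h\int_\R\psi'(t)V(x-hte)\,dt,\qquad E_e=[p_e,T]+ib_\sigma F_eb_\sigma.
\end{equation}
Thus $F_e$ is the derivative of $V$ in the direction $e$, smoothed over the long distance $h$. The following lemma shows that the remainder $E_e$ is negligible. It is here that the high dimension is used.

\begin{lemma}\label{L3.3}
There is an absolute constant $c_1>0$ such that, for all $\sigma\le1$,
\begin{align}
\|Tv_e\|_{S_2}+\|b_\sigma F_eb_\sigma\|_{S_2}&\le Ce^{\sigma/4}\varrho^{1/2}\|V\|_2,\label{e3.9}\\
\|Tv_e\one_{\{v_e^2>\Lambda\}}\|_{S_2}+\big(\E_e\|E_e\|_{S_2}^2\big)^{1/2}&\le Ce^{\sigma/4-c_1\Lambda}\varrho^{1/2}\|V\|_2.\label{e3.10}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{e3.4}, $g_\sigma\le Ce^{\sigma/4}g_0$. So it suffices to consider $\sigma=0$, and we write $g=g_0$.

We have that $v_e=e^{-u/m}m^{1/2}\,\omega\cdot e$. By \eqref{e3.3} and \eqref{e3.7}, $\int g^2v_e^8\,d^*p\le C\varrho$. Moreover, treating $u\ge-m\log2$ and $u<-m\log2$ separately,
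\begin{equation*}
\int_{\{v_e^2>\Lambda\}}g^2\,d^*p\le C\varrho\,(e^{-\Lambda/8}+2^{-m/2}).
\end{equation*}
The bounds for the two terms involving $v_e$ now follow from \eqref{e3.2} and the Cauchy--Schwarz inequality. The bound for $b_0F_eb_0$ follows from \eqref{e3.2} and $\|F_e\|_2\le C\|V\|_2$.

Since $\hat F_e(q)=i(q\cdot e)\hat\psi(hq\cdot e)\hat V(q)$, the kernel of $E_e$ in momentum space is
\begin{equation*}
b_0(p+q)\,(q\cdot e)\big(1-\hat\psi(hq\cdot e)\big)\hat V(q)\,b_0(p).
\end{equation*}
It vanishes unless $|q\cdot e|\ge1/h$. So by \eqref{e3.7},
\begin{equation}\label{e3.11}
\E_e\|E_e\|_{S_2}^2\le2\int|\hat V(q)|^2e^{-\Lambda^2/(2|q|^2)}|q|^2\rho(q)\,d^*q,
\end{equation}
where $\rho(q)=\int g(p+\frac q2)g(p-\frac q2)\,d^*p$. By symmetry, $\rho(q)$ is twice the integral over $\{p\cdot q\ge0\}$. On this set $|p+q/2|^2\ge|p|^2+|q|^2/4$, and $g$ is radially decreasing. We apply the Cauchy--Schwarz inequality, and substitute $|p|^2+|q|^2/4=me^{2u/m}$. This gives
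\begin{equation*}
\rho(q)^2\le C\varrho^2\int_\R f(u)^2e^u\Big(1-\frac{|q|^2}{4me^{2u/m}}\Big)_+^{m/2-1}\,du.
\end{equation*}
If $e^{2u/m}\le2$, then the last factor is at most $e^{-|q|^2/32}$. If $e^{2u/m}>2$, then we use that $f(u)^2e^u\le Ce^{-7u/2}$, and that the integrand vanishes unless $|q|^2\le4me^{2u/m}$. We obtain that
\begin{equation*}
|q|^2\rho(q)\le C\varrho\,(e^{-c|q|^2}+e^{-cm}).
\end{equation*}
For every $q$, one of $|q|^2$ and $\Lambda^2/|q|^2$ is at least $\Lambda$. Hence the right-hand side of \eqref{e3.11} is at most $Ce^{-c\Lambda}\varrho\|V\|_2^2$.
\end{proof}

Finally, we construct a weight which describes the boundary layer of $\Omega$ and dominates the functions $F_e$ on average.

\begin{lemma}\label{L3.4}
There is a function $w:\R^m\ra[0,2]$ with $\|w\|_1\le C\beta|\Omega|$ such that, for every $s\in\R$ and $V=\chi+sw$,
\begin{equation}\label{e3.12}
\E_e|F_e|\le Ch^{-1}(1+|s|)\,w.
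\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $hte$, where $t$ has density $|\psi'|/\|\psi'\|_1$, and $e$ is uniform on $\Sph^{m-1}$ and independent of $t$. Put
\begin{equation*}
w_0(x)=\int|\chi(x-x')-\chi(x)|\,d\mu(x'),\qquad w=\sum_{j\ge0}2^{-j}\mu^{*j}*w_0.
\end{equation*}
Then $0\le w_0\le w\le2$ and $\mu*w\le2w$. Since $\int\psi'=0$, we have that
\begin{equation*}
\E_e|F_e|\le h^{-1}\|\psi'\|_1\,(w_0+|s|\,\mu*w),
\end{equation*}
which gives \eqref{e3.12}. As $h^2\le m$, we have that $\int(1-\cos(q\cdot x'))\,d\mu(x')\le C\min\{1,|q|^2\}$. So, by Plancherel's theorem and \eqref{e3.6}, $\|w\|_1=2\|w_0\|_1\le CI\le C\beta|\Omega|$.
\end{proof}

\section{Uniform bounds for a determinant.}\label{S4}

Let $\eta\in(0,1)$ be a small absolute constant, to be fixed in Section~\ref{S5}. The constants $C,c$ do not depend on $\eta$. With $c_1$ as in Lemma~\ref{L3.3}, we put
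\begin{equation}\label{e4.1}
\Lambda=\eta^{4/5}m^{1/5},\qquad\theta=\frac{\Lambda^{1/2}}h=\frac{\eta^2}\Lambda,\qquad\delta=e^{-c_1\Lambda/5},\qquad B=(\beta+\delta)W.
\end{equation}
We take $m$ so large, depending on $\eta$, that $\Lambda\ge1$ and $\delta\le\min\{\theta,1/100\}$.

Let $z=\sigma+iy$ with $0<y\le1$. We define $g_z=f(u-z)$, $\kappa=g_\sigma/g_z$ and $\gamma=1/\kappa$. At each $p$, the number $\kappa$ is a convex combination of $e^{-iy/4}$ and $e^{-9iy/4}$. So
\begin{equation}\label{e4.2}
\tfrac12\le|\kappa|\le1,\qquad|\kappa-1|\le3y,\qquad-\im\kappa\ge y/5.
\end{equation}
The multipliers $\gamma_j=f^{(j)}(u-z)/g_\sigma$, $j=1,2$, are bounded by $C$.

Let $T$ be any self-adjoint trace class operator. By \eqref{e4.2}, $G=(\kappa-T)^{-1}$ exists and $\|G\|\le5/y$. Since $\im G=G^*(-\im\kappa)G=G(-\im\kappa)G^*$, we have that
\begin{equation}\label{e4.3}
G^*G\le\frac5y\im G,\qquad GG^*\le\frac5y\im G.
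\end{equation}
We define $\log\det(1-\gamma T)$ to be continuous in $T$ and zero at $T=0$, and we put
\begin{equation*}
\xi[T]=-\pi^{-1}\im\log\det(1-\gamma T).
\end{equation*}
The derivative of $\log\det(1-\gamma T)$ in the direction $S$ is $-\Tr(GS)$. In particular, $\xi[T]$ is non-decreasing in $T$. We first show that $\xi$ is a smoothed counting function.

\begin{lemma}\label{L4.1}
Let $y=\delta^3$ and $T=b_\sigma\chi b_\sigma$. Then
\begin{equation*}
n(\sigma-5\delta)-C\delta e^\sigma W\le\xi[T]\le n(\sigma+5\delta)+C\delta e^\sigma W.
\end{equation*}
\end{lemma}

\begin{proof}
We have that $T\ge0$ and $\Tr T\le Ce^\sigma W$. Let $T_1=T\one_{[0,1-\delta)}(T)$. By \eqref{e3.4}, the non-negative operator $T-T_1$ has rank at most $n(\sigma+5\delta)$. A perturbation $t\langle\varphi,\cdot\rangle\varphi$, $t>0$, multiplies the determinant by $1-t\langle\varphi,G\varphi\rangle$. This number lies in the lower half-plane, so $\xi$ increases by at most $1$. Hence $\xi[T]\le\xi[T_1]+n(\sigma+5\delta)$. For $0\le t\le1$ we have that $\|(\kappa-tT_1)^{-1}\|\le2/\delta$, and so $\|\im(\kappa-tT_1)^{-1}\|\le12y/\delta^2=12\delta$. Therefore
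\begin{equation*}
\xi[T_1]=\frac1\pi\int_0^1\Tr\big(T_1\im(\kappa-tT_1)^{-1}\big)\,dt\le C\delta\Tr T.
\end{equation*}

For the lower bound let $P=\one_{[1+\delta,\infty)}(T)$. Then $n(\sigma-5\delta)\le\Tr P\le\Tr T$ by \eqref{e3.4}, and $\xi[T]\ge\xi[(1+\delta)P]$. The eigenvalues $\mu_j$ of $P\gamma P$ on the range of $P$ satisfy $\im\mu_j>0$ and $|\mu_j-1|\le6y$. For $0<t\le1$, each factor of
\begin{equation*}
\det\big(1-t(1+\delta)\gamma P\big)=\prod_j\big(1-t(1+\delta)\mu_j\big)
\end{equation*}
lies in the lower half-plane, and at $t=1$ it equals $-\delta+O(\delta^3)$. Hence $\xi[(1+\delta)P]\ge(1-C\delta^2)\Tr P$.
\end{proof}

For the rest of this section $w$ is as in Lemma~\ref{L3.4}, $s\in\R$, $b=b_\sigma$, and
\begin{equation*}
V=\chi+sw,\qquad T=bVb,\qquad D(z,s)=\log\det(1-\gamma T),
\end{equation*}
\begin{equation*}
X(z,s)=-\im\partial_sD(z,s)=\Tr\big((\im G)\,bwb\big)\ge0.
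\end{equation*}
By \eqref{e3.1} and Lemma~\ref{L3.4},
\begin{equation}\label{e4.4}
X(z,s)\le|\partial_sD(z,s)|\le Ce^\sigma B/y.
\end{equation}
We denote derivatives with respect to $z$ by primes. If $\Omega$ had no boundary, then $D$ would be a multiple of $e^z$, just as $W(\lambda)$ is a multiple of $\lambda^{m/2}$. The next lemma gives an exact formula for the deviation.

\begin{lemma}\label{L4.2}
The function $D(\cdot,s)$ is holomorphic. With $A=\kappa GT$, we have that
\begin{equation}\label{e4.5}
|D|+|D'|\le C(1+|s|)e^\sigma W/y,
\end{equation}
\begin{equation}\label{e4.6}
D'-D''=\E_e\Tr\big(\gamma_1\kappa G\,[p_e,T]\,G\kappa\gamma_1Av_e\big).
\end{equation}
\end{lemma}

\begin{proof}
For a multiplier $g\in L^1(\R^m)$ let
\begin{equation*}
\Delta(g)=\det\big(1-|V|^{1/2}\,g\,|V|^{1/2}\sgn V\big).
\end{equation*}
The operator in this determinant depends linearly on $g$, and its trace norm is at most $\|V\|_1\int|g|\,d^*p$. So $\Delta$ is an entire function on $L^1$. If $\phi$ is bounded, then $\Delta(\phi g_\sigma)=\det(1-\phi T)$. In particular $e^D=\Delta(g_z)$, and $D$ is holomorphic.

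Let $\mathcal L=\log\Delta$ near $g_z$. Since $A=(1-T\gamma)^{-1}T=T(1-\gamma T)^{-1}$, the derivatives of $\mathcal L$ at $g_z$ are
\begin{equation}\label{e4.7}
d\mathcal L[\phi g_\sigma]=-\Tr(\phi A),\qquad d^2\mathcal L[\phi_1g_\sigma,\phi_2g_\sigma]=-\Tr(\phi_1A\phi_2A)
\end{equation}
for bounded multipliers. Consequently
\begin{equation}\label{e4.8}
D'=\Tr(\gamma_1A),\qquad D''=-\Tr(\gamma_2A)-\Tr(\gamma_1A\gamma_1A).
\end{equation}
As $\|G\|\le5/y$ and $\|T\|_{S_1}\le C(1+|s|)e^\sigma W$, this gives the bound for $D'$ in \eqref{e4.5}. The bound for $D$ follows in the same way from $D=-\int_0^1\Tr((\kappa-tT)^{-1}T)\,dt$.

The functions $p_eb$ and $v_eb$ belong to $L^2$, and $A=T+T\gamma T+T\gamma A\gamma T$. So by \eqref{e3.1}, $T$ and $A$ remain of trace class when they are multiplied on either or both sides by $p_e$ or $v_e$. By truncation, \eqref{e4.7} extends to bounded multiples of $p_e$ and $v_e$, and these multipliers may be moved cyclically under the trace.

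Conjugation by $e^{ite\cdot x}$ commutes with $V$ and translates $g$. Hence $\Delta$ is invariant under translations of $g$, and $d\Delta(g)[\partial_eg]=0$ for all $g\in W^{1,1}(\R^m)$. We apply this to $g=g_z+tg^\sharp$, where $g^\sharp=p_e\gamma_1g_\sigma$, and differentiate at $t=0$. Both $g_z$ and $g^\sharp$ belong to $W^{1,1}$, and
\begin{equation*}
\partial_eg_z=v_e\gamma_1g_\sigma,\qquad\partial_eg^\sharp=(\gamma_1+p_ev_e\gamma_2)g_\sigma.
\end{equation*}
We obtain that $d^2\mathcal L[\partial_eg_z,g^\sharp]+d\mathcal L[\partial_eg^\sharp]=0$, that is,
\begin{equation*}
\Tr(v_e\gamma_1Ap_e\gamma_1A)+\Tr\big((\gamma_1+p_ev_e\gamma_2)A\big)=0.
\end{equation*}
We now write $Ap_e=p_eA-[p_e,A]$ and average over $e$. Since $\E_e\,p_ev_e=1$, \eqref{e4.8} gives
\begin{equation*}
D'-D''=\E_e\Tr\big(\gamma_1[p_e,A]\gamma_1Av_e\big).
\end{equation*}
Finally, $(1-T\gamma)[p_e,A](1-\gamma T)=[p_e,T]$, because $\gamma$ commutes with $p_e$. So $[p_e,A]=\kappa G[p_e,T]G\kappa$, and \eqref{e4.6} follows.
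\end{proof}

\begin{lemma}\label{L4.3}
For $\sigma\le1$, $\delta^3\le y\le1$ and $s\in\R$,
\begin{equation}\label{e4.9}
|D'-D''|\le\frac{C\theta}{y^2}\Big((1+|s|)X(z,s)+(1+|s|)^2e^{\sigma/2}B\Big).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{e4.6} we substitute $[p_e,T]=-ibF_eb+E_e$ from \eqref{e3.8}. In the term with $F_e$ we split $v_e$ into $\tilde v_e=v_e\one_{\{v_e^2\le\Lambda\}}$ and $v_e-\tilde v_e$.

Since $A=\kappa G\kappa-\kappa$, we have that $\|A\tilde v_e\|\le C\Lambda^{1/2}/y$. So by \eqref{e4.3}, the term containing $F_e$ and $\tilde v_e$ is bounded in modulus by
\begin{equation*}
\frac{C\Lambda^{1/2}}y\,\big\||F_e|^{1/2}bG\big\|_{S_2}\big\|Gb|F_e|^{1/2}\big\|_{S_2}\le\frac{C\Lambda^{1/2}}{y^2}\Tr\big((\im G)\,b|F_e|b\big).
\end{equation*}
The last trace is a positive linear functional of $|F_e|$. By \eqref{e3.12}, the average over $e$ is at most $C\theta y^{-2}(1+|s|)X(z,s)$.

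In the two remaining terms we write $A=\kappa GT$. They are bounded by
\begin{equation*}
Cy^{-3}\Big(\|E_e\|_{S_2}\|Tv_e\|_{S_2}+\|bF_eb\|_{S_2}\|T(v_e-\tilde v_e)\|_{S_2}\Big).
\end{equation*}
We have that $\varrho\|V\|_2^2\le C(1+|s|)^2W$ and $e^{-c_1\Lambda}=\delta^5$. So by Lemma~\ref{L3.3}, the average over $e$ is at most $Cy^{-3}\delta^5(1+|s|)^2e^{\sigma/2}W$. Since $y\ge\delta^3$ and $\delta\le\theta$, we have that $y^{-3}\delta^5W\le\theta y^{-2}B$.
\end{proof}

The bound \eqref{e4.4} for $X$ is too weak when $y$ is small. However, $X$ is itself a derivative of $D$, so that after averaging over $s$ we can use \eqref{e4.9} to improve it. This gives the main estimate.

\begin{lemma}\label{L4.4}
Let $\eta$ be smaller than a suitable absolute constant. Then there is $\nu\in\R$ with $|\nu|\le CW$ such that, for all $\sigma\le1$,
\begin{equation}\label{e4.10}
\big|-\pi^{-1}\im D(\sigma+i\delta^3,0)-\nu e^\sigma\big|\le Ce^{\sigma/2}(\eta\beta+\delta)W.
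\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=D-D'$, so that $\Phi'=D'-D''$ and $(e^{-z}D)'=-e^{-z}\Phi$. Fix $\sigma\le1$, and put $z_1=\sigma+i$ and $B_\sigma=e^{\sigma/2}B$.

We first integrate along the line $y=1$. By \eqref{e4.5}, $\Phi$ tends to $0$ at the left end of this line. So \eqref{e4.9} and \eqref{e4.4} give
\begin{equation}\label{e4.11}
|\Phi(z_1,s)|\le C\theta(1+|s|)^2B_\sigma.
\end{equation}
A second integration, from $i$ to $z_1$, gives
\begin{equation}\label{e4.12}
|D(z_1,0)-e^\sigma D(i,0)|\le C\theta B_\sigma.
\end{equation}

Next let $z=\sigma+iy$ with $\delta^3\le y\le1$, and put $\mathcal E(y,s)=|D(z,s)-e^{z-z_1}D(z_1,s)|$. We integrate twice along the vertical segment from $z_1$ to $z$. By \eqref{e4.1}, $\theta\le\eta^2$ and $\theta\log(\delta^{-3})\le C\eta^2$. So \eqref{e4.9} and \eqref{e4.11} give
\begin{align}
\mathcal E(y,s)&\le|\Phi(z_1,s)|+\int_y^1t\,|\Phi'(\sigma+it,s)|\,dt\notag\\
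&\le C\eta^2(1+|s|)^2B_\sigma+C\theta(1+|s|)\int_{\delta^3}^1X(\sigma+it,s)\,\frac{dt}t.\label{e4.13}
\end{align}

Let $\varphi(s)=(1+s^2)^{-2}$ and
\begin{equation*}
M=\sup_{\delta^3\le t\le1}\int_\R\varphi(s)X(\sigma+it,s)\,ds,
\end{equation*}
which is finite by \eqref{e4.4}. We integrate by parts in $s$, which is justified by \eqref{e4.5}, and obtain that
\begin{equation*}
\int\varphi(s)X(z,s)\,ds=\im\int\varphi'(s)D(z,s)\,ds\le\Big|\int\varphi(s)\,\partial_sD(z_1,s)\,ds\Big|+\int|\varphi'(s)|\,\mathcal E(y,s)\,ds.
\end{equation*}
The first term on the right-hand side is at most $CB_\sigma$ by \eqref{e4.4}. For the second we use \eqref{e4.13}, together with $(1+|s|)|\varphi'(s)|\le8\varphi(s)$ and the integrability of $(1+|s|)^2|\varphi'(s)|$. Taking the supremum over $y$, we find that $M\le CB_\sigma+C\eta^2M$. Hence, if $\eta$ is small enough,
\begin{equation}\label{e4.14}
M\le CB_\sigma.
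\end{equation}

Now let $y=\delta^3$, and let $K$ be either $[0,\eta]$ or $[-\eta,0]$. Since $\varphi\ge1/4$ on $K$, \eqref{e4.13} and \eqref{e4.14} give
\begin{equation*}
\frac1\eta\int_K\mathcal E(y,s)\,ds\le C\eta^2B_\sigma+C\eta M\le C\eta B_\sigma.
\end{equation*}
By \eqref{e4.4}, $|D(z_1,s)-D(z_1,0)|\le C\eta B_\sigma$ for $s\in K$. By \eqref{e4.5}, $|D(i,0)|\le CW$. We combine these bounds with \eqref{e4.12} and $|e^{z-z_1}-e^{-i}|\le\delta^3$, and obtain that
\begin{equation}\label{e4.15}
\frac1\eta\int_K\big|D(z,s)-e^\sigma e^{-i}D(i,0)\big|\,ds\le Ce^{\sigma/2}(\eta\beta+\delta)W.
\end{equation}
Put $\nu=-\pi^{-1}\im(e^{-i}D(i,0))$. As $X\ge0$, the function $s\mapsto-\im D(z,s)$ is non-decreasing. So its value at $0$ lies between its averages over $[-\eta,0]$ and $[0,\eta]$, and \eqref{e4.10} follows from \eqref{e4.15}.
\end{proof}

There are two obstructions to removing the term $e^{-cm^{1/5}}$ from \eqref{e1.4} by this method. (i) Each dyadic range of $t$ in \eqref{e4.13} contributes the same error $\theta B_\sigma$, so the number of ranges has to be small compared with $1/\theta$. (ii) The bound \eqref{e3.10} is exponentially small, but it is divided by a power of $y$ in the proof of Lemma~\ref{L4.3}. Both matter only when $\beta$ is of order $\delta$ or smaller.

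\section{Proof of Theorem~\ref{T1}(ii).}\label{S5}

\begin{proof}
As in Section~\ref{S3}, we take $\lambda=m$. If $T=b_\sigma\chi b_\sigma$ and $y=\delta^3$, then $\xi[T]=-\pi^{-1}\im D(\sigma+i\delta^3,0)$. We apply Lemmata~\ref{L4.1} and~\ref{L4.4} at the point $5\delta$, and use that $|\nu|\le CW$. Together with Lemma~\ref{L3.1}, this gives
\begin{equation}\label{e5.1}
N(m)\le n(0)\le\nu+C(\eta\beta+\delta)W.
\end{equation}
Applying the same two lemmata at the point $\sigma-5\delta$, we obtain that
\begin{equation}\label{e5.2}
n(\sigma)\ge\nu e^\sigma-Ce^{\sigma/2}(\eta\beta+\delta)W,\quad\sigma\le0.
\end{equation}
We insert \eqref{e5.2} in \eqref{e3.5}. Since $\alpha<1/2$, the error term is integrable against $e^{-\alpha\sigma}$, and so
\begin{equation*}
\frac\alpha{1-\alpha}\,\nu\le\Big(\frac\alpha{1-\alpha}-c\beta\Big)W+C(\eta\beta+\delta)W.
\end{equation*}
Hence, by \eqref{e5.1},
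\begin{equation}\label{e5.3}
N(m)\le\big(1+C\delta-(c-C\eta)\beta\big)W.
\end{equation}
The constants in \eqref{e5.3} do not depend on $\eta$, $m$ or $\Omega$. We now fix $\eta$ so small that Lemma~\ref{L4.4} applies and $C\eta\le c/2$. By \eqref{e4.1}, $\delta=\exp(-c_1\eta^{4/5}m^{1/5}/5)$. So there are absolute constants $c>0$ and $m_0$ such that $C\delta\le e^{-cm^{1/5}}$ for all $m\ge m_0$. This proves \eqref{e1.4} for $\lambda=m$, and the general case follows by dilation.
\end{proof}

The proof rests on two facts about the counting function $n$, and both are measured by the same boundary layer $\beta$. In every dimension, an average of $n$ lies below the Weyl term by a fixed multiple of $\beta W$ (Section~\ref{S3}). In high dimensions, $n$ differs from a multiple of the Weyl term by only a small multiple of $\beta W$, up to the error $C\delta W$ (Section~\ref{S4}). The gain therefore outweighs the oscillation.

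\end{document}
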